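\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\one{\mathbf{1}}
\newcommand\nm[1]{\lVert#1\rVert}
\newcommand\Id{\mathrm{Id}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}

\title{Colouring Edges in Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edges of an unknown graph of maximum degree $\Delta$ arrive in a uniformly random order. We know how many there are, and we must colour each one on arrival so that adjacent edges get different colours. How many colours do we need beyond the obvious $\Delta$? We show that the answer is $\Delta^{1/3}$, up to a factor polylogarithmic in the number of vertices. In an adversarial order, $\Omega(\Delta^{1/2})$ extra colours are known to be necessary. Our algorithm gets past this square-root barrier by using an inner product rule to rebalance every colour class shortly before the input ends.
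\end{abstract}

\section{Introduction}
This paper concerns the following colouring problem. A simple graph $G$ with $n$ vertices, $m$ edges and maximum degree at most $\Delta\le n$ is hidden from us, although we are told these three numbers. Its edges are presented in a uniformly random order. Each edge has to be given a permanent colour before the next one appears, and edges that share a vertex must receive different colours. How few colours can we get away with?

Formally, an \emph{online algorithm} is a (possibly randomised) rule that chooses the colour of each edge using only $n$, $m$, $\Delta$ and the edges seen so far. Its \emph{excess} is the number of colours it uses, minus $\Delta$. With the whole graph in view, excess $1$ is attainable by Vizing's theorem~\cite{Vizing}, while the greedy online algorithm guarantees excess $\Delta-1$. Our aim is to locate the truth between these two bounds. Two lines of earlier work lead to this question.

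First, there is the literature on online edge colouring itself. Bar-Noy, Motwani and Naor~\cite{BMN} showed that the greedy algorithm is optimal when $\Delta$ is very small and the order is adversarial, and conjectured that excess $o(\Delta)$ is possible once $\Delta/\log n\to\infty$. Random orders were studied by Aggarwal, Motwani, Shah and Zhu~\cite{AMSZ}, who were motivated by switch scheduling, and by Bahmani, Mehta and Motwani~\cite{BMM}. Bhattacharya, Grandoni and Wajc~\cite{BGW} proved the conjecture for random orders; see also~\cite{KLSST,DGS}. Blikstad, Svensson, Vintan and Wajc~\cite{BSVW} then proved it for adversarial orders, and later found the sharp degree thresholds for beating the greedy algorithm~\cite{BSVW2}.

These results leave the size of the excess undetermined. The best published upper bound that we know of, even for random orders, is the bound of $\Delta^{3/4}$ (up to logarithmic factors) from~\cite{BSVW}. For adversarial orders, the excess is $\Omega(\Delta^{1/2})$ by work of Cohen and Wajc~\cite{CW} and of Cohen, Peng and Wajc~\cite{CPW}. For random orders, we know of no earlier lower bound that grows like a power of $\Delta$ when $n$ is polynomial in $\Delta$.

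Second, edge colouring is a problem of partitioning vectors into bins. Identify an edge $uv$ with the vector $\one_u+\one_v$ and a colour with a bin; for a regular graph, small excess means that the sum in every bin ends up close to the all-ones vector. Aru, Narayanan, Scott and Venkatesan~\cite{ANSV} showed that for random vectors of fixed dimension, the square-root fluctuations of a random partition can be avoided. Their \emph{inner product rule} sends each vector to the bin whose current sum has the least inner product with it, so that imbalances tend to undo themselves. In our problem the dimension is large and no coordinate of a bin may ever exceed $1$, so their rule cannot be used as it stands. We shall see that a reweighting that resembles it still breaks the square-root barrier.

\section{Our results}\label{s:results}
We begin with some conventions. We write $V$ for the vertex set, and $d_F(v)$, $N_F(v)$ and $A(F)$ for the degrees, neighbourhoods and adjacency matrix of a graph $F$ on $V$. The indicator vector of a set $S$ is $\one_S$, and $\one=\one_V$. Throughout, $L=\log n$. An event holds \emph{with high probability} if it fails with probability $O(n^{-K})$, where $K$ is an arbitrarily large constant on which other implied constants may depend; we intersect polynomially many such events without comment.

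Since $m$ is known, an algorithm can sample $m$ independent uniform points of $[0,1]$ and attach them, in increasing order, to the arriving edges. We may therefore assume that the edges arrive at independent uniform \emph{times} in $[0,1]$, and that the algorithm sees these times.

Our first result is a lower bound that applies to every algorithm.

\begin{proposition}\label{lower}
There is a constant $c_0>0$ with the following property. For every online algorithm and every large $\Delta$, there is a bipartite graph with maximum degree $\Delta$ and at most $4\Delta^4$ vertices on which the algorithm has excess at least $c_0\Delta^{1/3}$ with probability $1-o(1)$ as $\Delta\to\infty$.
\end{proposition}

The exponent reflects a dilemma. When about $r$ edges per vertex are still to come, the final degree of a vertex is known only to within $\sqrt r$, so we cannot yet tell which vertices can afford to miss a colour. On the other hand, $r$ more edges per vertex cannot bring the proportion of vertices missing a given colour much below $1/r$, and this wastes $\Delta/r$ colours per vertex. The two costs agree when $r=\Delta^{2/3}$.

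Our main result shows that this lower bound is tight up to logarithmic factors.

\begin{theorem}\label{upper}
There is a randomised online algorithm, using polynomially many arithmetic operations, whose excess on every graph is, with high probability,
\[O\big(\Delta^{1/3}(\log n)^{20}\big).\]
If $\Delta\ge(\log n)^{30}$, then the exponent $20$ may be replaced by $11$.
\end{theorem}

In outline, the algorithm first builds about $\Delta$ colour classes, each leaving roughly a $\Delta^{-1/3}$ fraction of the vertices uncovered. It then completes these classes using the last $\Delta^{-1/3}$ fraction of the edges. The difficulty is that the number of uncovered neighbours of a vertex fluctuates by $\sqrt\Delta$, and a greedy completion need not remove this imbalance. We therefore make a late edge less likely to receive a colour when it has a large inner product with the imbalance of that colour. The inner product used here is not the Euclidean one, but is learnt from an earlier part of the input.

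This step resembles the inner product rule of~\cite{ANSV}. Our proof borrows several ideas. The martingale weights with which we build the colour classes are due to Blikstad, Svensson, Vintan and Wajc~\cite{BSVW,BSVW2}; what we add is a concentration estimate that is sensitive to the cuts of the graph. Reweighting edges to improve regularity is in the spirit of regularity boosting in design theory~\cite{GKLO}. The completion is a weighted random greedy matching process, of the kind analysed by Bennett and Bohman~\cite{BB}. Finally, we estimate degrees using the Laplace mechanism from differential privacy~\cite{DMNS}, so that the estimates say almost nothing about any single future edge.

We prove Proposition~\ref{lower} in Section~\ref{s:lower}. Section~\ref{s:weighted} analyses the martingale weights, and Section~\ref{s:ip} introduces our inner product rule. The proof of Theorem~\ref{upper} is finished in Section~\ref{s:complete}, and Section~\ref{s:conc} collects some open problems.

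\section{The lower bound}\label{s:lower}
We work in the bipartite configuration model: each vertex has as many points as its prescribed degree, and the points on the two sides are paired uniformly at random. We need the following consequence of McKay's enumeration formula~\cite{McKay}.

\begin{proposition}\label{simple}
If a bipartite configuration model has $m$ edges and maximum degree $\Delta$, where $\Delta^4=o(m)$, then the resulting multigraph is simple with probability at least $\exp(-\Delta^2/2-o(1))$. \qed
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{lower}]
Fix a small constant $\gamma>0$ and let $\Delta$ be large; implied constants in this proof do not depend on $\gamma$. Put
\[r=\Delta^{2/3},\qquad s=\lfloor\gamma\Delta^{1/3}\rfloor,\qquad q=\lfloor\gamma s\rfloor,\qquad N=2\Delta^4,\qquad g=\frac{sN}{2\Delta}.\]
Take vertex classes $A$ and $B$ of sizes $N$ and $N-g$. A uniformly random half of the vertices of $A$ are \emph{tight} and have degree $\Delta$, the other vertices of $A$ have degree $\Delta-s$, and all vertices of $B$ have degree $\Delta$. Both sides have $(N-g)\Delta$ points. We run the algorithm on the configuration model with these degrees, naming the colours in order of first use. We halt it if it meets a repeated edge or asks for more than $\Delta+q$ colours, and say that it \emph{succeeds} if it is never halted.

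Let $t_0=1-r/\Delta$ and $t_1=1-q/\Delta$. Let $E$ be the event that for all $t\in[t_0,t_1]$, every vertex has between $(1-t)\Delta/2$ and $2(1-t)\Delta$ edges arriving after time $t$. By the Chernoff bound, $E$ has probability $1-o(1)$ conditionally on any outcome of the multigraph.

At any moment, let $A_c\subset A$ and $B_c\subset B$ be the sets of vertices missing the colour $c\le\Delta+q$. Colour classes are matchings, so we always have $|A_c|=|B_c|+g$.

\begin{claim}\label{slow}
With probability $1-e^{-\Omega(\Delta^3)}$, either $E$ fails or, for every colour $c$, at most $128\gamma g$ edges arriving in $(t_0,t_1]$ receive the colour $c$ at a moment when $|B_c|\le g$.
\end{claim}
\begin{proof}
Reveal the degrees and the sorted list of arrival times, and then reveal the edges in order; each new edge joins a uniformly random pair of unused points. Consider those of the last $2rN$ steps before which $|B_c|\le g$ and the numbers of unused points at any two vertices are within a factor of $4$. On $E$, these include all the steps in the claim. At such a step, the new edge joins $A_c$ to $B_c$ with conditional probability at most
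\[16\cdot\frac{2g}{N}\cdot\frac{g}{N-g}\le\frac{64g^2}{N^2}.\]
The number of times this happens is thus dominated by a binomial variable with mean at most $128rg^2/N\le64\gamma g$. As $\gamma g\ge\Delta^3$, the Chernoff bound and a union bound over the colours finish the proof.
\end{proof}

Call a colour $c$ \emph{scarce} if $|B_c|\le g$ at time $t_0$. For $a\in A$, let $h_a$ be the number of scarce colours missing from $a$ at time $t_0$, and put $h'_a=\min(h_a,s)$.

\begin{claim}\label{blind}
With probability $1-e^{-\Omega(\Delta^3)}$, we have
\[\sum_{a\text{ tight}}h'_a\ge\frac12\sum_{a\in A}h'_a-O(\gamma sN).\]
\end{claim}
\begin{proof}
Let $z_a$ be $\Delta$ minus the degree of $a$ at time $t_0$. Given $(z_a)_{a\in A}$, the law of the input up to time $t_0$, and hence the law of $(h'_a)_{a\in A}$, does not depend on which vertices are tight.

The law of $z_a$ is $\mathrm{Bin}(\Delta,r/\Delta)$ if $a$ is tight, and is that of $s+Z$ otherwise, where $Z\sim\mathrm{Bin}(\Delta-s,r/\Delta)$. The former is a mixture of the laws of $Z+j$ for $0\le j\le s$. By unimodality, the total variation distance between $Z$ and $Z+1$ is $\max_j\P(Z=j)=O(r^{-1/2})$. So the two possible laws of $z_a$ are at distance $O(s/\sqrt r)=O(\gamma)$.

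Consider an auxiliary experiment in which each vertex of $A$ is tight independently with probability $1/2$, the $z_a$ are drawn from the laws above, and $(h'_a)$ is drawn from its conditional law given $(z_a)$, being zero if that law is undefined. The real experiment is this one conditioned on there being exactly $N/2$ tight vertices, an event of probability at least $1/(N+1)$.

In the auxiliary experiment, the variables $\pi_a=\P(a\text{ is tight}\mid z_a)$ are independent and satisfy $\E|\pi_a-1/2|=O(\gamma)$. Moreover, given $(z_a)$ and $(h'_a)$, the vertices are tight independently with probabilities $\pi_a$. Two applications of Hoeffding's inequality show that, outside an event of probability $2e^{-\gamma^2N}$,
\[\sum_{a\in A}|\pi_a-1/2|=O(\gamma N)\qquad\text{and}\qquad\sum_{a\text{ tight}}h'_a\ge\sum_{a\in A}\pi_ah'_a-\gamma sN.\]
The claim follows.
\end{proof}

By Proposition~\ref{simple}, even after conditioning on the multigraph being simple, $E$ and the conclusions of both claims hold with probability $1-o(1)$. Suppose that they hold and that the algorithm succeeds; we shall reach a contradiction.

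At most $2qN$ edges arrive after $t_1$, and each vertex of $B$ ends up missing exactly $q$ colours, so $\sum_c|B_c|\le3qN$ at time $t_1$. By Claim~\ref{slow}, a colour that is not scarce has $|B_c|\ge g/2$ at that time. There are therefore at most $6qN/g\le12\gamma\Delta$ such colours. In particular, at least $\Delta/2$ colours are scarce, and since $|A_c|\ge g$ for each of them, we have $\sum_ah_a\ge g\Delta/2=sN/4$.

Let $u_a$ be the number of edges at $a$ that receive a scarce colour after $t_0$. Claim~\ref{slow} gives
\[\sum_{a\in A}u_a\le2\Delta\cdot128\gamma g+2qN=O(\gamma sN).\]
Every $a\in A$ ends up missing at most $q+s$ colours, so $h_a-h'_a\le u_a+q$, and hence $\sum_ah'_a\ge sN/4-O(\gamma sN)$. A tight vertex ends up missing only $q$ colours, so it has $h'_a\le u_a+q$, and hence $\sum_{a\text{ tight}}h'_a=O(\gamma sN)$. For small $\gamma$, these two bounds contradict Claim~\ref{blind}.

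Thus the excess is greater than $q$ with probability $1-o(1)$ on our random simple graph. By averaging, the same is true for some fixed graph.
\end{proof}

\section{The weighted rule}\label{s:weighted}
From now on, $n$ is sufficiently large. Our main tool is Freedman's inequality~\cite{Freedman}; for the version in continuous time, see~\cite{vdG}. It includes Bernstein's inequality for independent sums as a special case.

\begin{proposition}\label{freedman}
Let $M$ be a martingale, in discrete or continuous time, with jumps at most $J$ in absolute value and predictable quadratic variation $\langle M\rangle$. For all $z,\Sigma>0$,
\[\P\big(|M_t-M_0|\ge z\text{ and }\langle M\rangle_t\le\Sigma\text{ for some }t\big)\le2\exp\left(-\frac{z^2}{2(\Sigma+Jz)}\right).\]
In particular, with high probability, $|M_t-M_0|=O(\sqrt{\Sigma L}+JL)$ whenever $\langle M\rangle_t\le\Sigma$. \qed
\end{proposition}

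Take a palette of $k$ colours, where $L^8\le k\le n$, and put $\ell=L^3/\sqrt k$. Let $F$ be a simple graph on $V$ whose edges arrive in a fixed order, each carrying a number $r_e\in[\ell,1]$, these numbers being non-increasing. We call $F$ \emph{paced} if for every vertex $v$ and every $r\in[\ell,1]$,
\begin{enumerate}
\item[(P1)] at most $(1-r)k$ edges at $v$ have $r_e\ge r$, and
\item[(P2)] at most $10rk$ edges at $v$ have $r_e\le r$.
\end{enumerate}

The \emph{weighted rule} keeps a weight $X_v^c$, initially $1$, for each vertex $v$ and colour $c$. To treat an edge $e=uv$, it sets
\[x_e=\frac{1-\ell/r_e}{k}\qquad\text{and}\qquad p_e^c=x_eX_u^cX_v^c,\]
and \emph{selects} $e$ for at most one colour, choosing $c$ with probability $p_e^c$. Writing $I_e^c$ for the indicator that $c$ is chosen, it then multiplies both $X_u^c$ and $X_v^c$ by $(1-I_e^c)/(1-p_e^c)$, for every $c$.

After the last edge, we attach a \emph{loop} $\{v\}$ to each vertex, with a mass $x_v\ge0$ such that
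\[\mu_v=1-x_v-\sum_{e\ni v}x_e\ge\ell.\]
Independently for all $v$ and $c$, this loop is selected for $c$ with probability $p_v^c=x_vX_v^c$, and $I_v^c$ is the corresponding indicator. The rule \emph{fails}, and stops, if one of its instructions cannot be carried out.

We refer to edges and loops together as \emph{items}. The items selected for a colour $c$ are disjoint, and we write $U^c$ for the set of vertices that they leave uncovered. For $a\in\R^V$ and an item $f$, put $a(f)=\sum_{v\in f}a_v$, and define
\[\mathcal E(a)=\sum_fx_fa(f)^2.\]

\begin{lemma}\label{weighted}
Fix a paced graph and loop masses as above. With high probability, the weighted rule does not fail, and for every vertex $v$,
\begin{enumerate}
\item[(a)] $O(\ell kL)$ edges at $v$ are selected for no colour, and
\item[(b)] $\sum_cI_v^c\le kx_v+O(L\sqrt{kx_v}+L^2)$, and $v\in U^c$ for $O(\mu_vk)$ colours $c$.
\end{enumerate}
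Moreover, for each fixed $a\in\R^V$ and each colour $c$, with high probability,
\begin{equation}\label{energy}
|\langle a,\one_{U^c}-\mu\rangle|=O\Big(L^2\sqrt{\mathcal E(a)}+L^2\nm{a}_\infty\Big).
\end{equation}
\end{lemma}

The point of~\eqref{energy} is that $\mathcal E(a)$ can be far smaller than $\nm a_2^2$. This happens when $a$ is nearly orthogonal to most edges, and these are exactly the directions in which an imbalance would be hard to correct later.

\begin{proof}
For an edge $e=vw$, let $X^c_{w,e}$ be the process $X_w^c$ frozen just before $e$ is treated. Put $Y_e^c=X^c_{v,e}X^c_{w,e}$, and for a loop put $Y_v^c=X_v^c$. We call all these processes \emph{terms} of colour $c$. An edge $e$ \emph{affects} a term if the term is not yet frozen and involves an end of $e$. The only term of colour $c$ involving both ends of $e$ is frozen before $e$ is treated, so each affected term is multiplied by $(1-I_e^c)/(1-p_e^c)$ exactly once. Hence every term is a martingale.

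Call the current state \emph{good} if
\begin{equation}\label{good}
\Big|\sum_{e=vw\in K}x_e(X^c_{w,e}-1)\Big|\le\frac\ell4\qquad\text{and}\qquad\Big|\frac1k\sum_cY_e^c-1\Big|\le\frac\ell{r_e},
\end{equation}
the first for all $v$, $c$ and all sets $K$ of consecutive edges at $v$, and the second for all edges $e$. The initial state is good, and we stop the process at the first state that is not.

The update rule shows that as long as $X_v^c>0$,
\begin{equation}\label{recip}
\frac1{X_v^c}=1-\sum_{e=vw\text{ treated}}x_eX^c_{w,e}.
\end{equation}
Suppose that the state is good and that $e$ is an untreated edge. By~\eqref{good}, \eqref{recip} and (P1), every weight is at most $2/r_e$. If $e$ is the next edge, then $p_e^c\le4/(k\ell^2)\le1/2$ and
\begin{equation}\label{total}
1-2\ell/r_e\le\sum_cp_e^c\le1,
\end{equation}
so $e$ can be treated. In a good state, we also have
\begin{equation}\label{future}
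\sum_{f\ni v\text{ untreated}}x_fY_f^c\le1,
\end{equation}
where the sum includes the loop. Indeed, if $z$ is the total mass of the untreated items at $v$ and $X_v^c>0$, then this sum is at most $X_v^c(z+\ell/4)$, while $1/X_v^c\ge\mu_v+z-\ell/4$. In particular, $x_vX_v^c\le1$.

\begin{claim}\label{terms}
Let $M$ be a fixed non-negative linear combination of terms, with initial value $M_0$. Let $M_e^c$ be the contribution to $M$, just before $e$ is treated, of the terms of colour $c$ affected by $e$. If $M_e^c\le J$ whenever $e$ is treated, then with high probability, throughout the stopped process,
\[|M-M_0|=O\big(L\sqrt{JM_0}+L^2J\big)\qquad\text{and}\qquad\sum_{e\text{ treated}}\sum_cp_e^cM_e^c=O(LM_0+L^3J).\]
\end{claim}
\begin{proof}
Divide the edges into $O(L)$ \emph{blocks} of the form $\{e:r/2<r_e\le r\}$, where $r$ is a power of $1/2$. By (P2) and~\eqref{good}, the sum of $p_e^c$ over the treated edges of one block at one vertex is at most $(4/r)(10r+\ell/4)\le41$. So within a block, each term grows by at most a constant factor, and the probabilities $p_e^c$ of the edges affecting it have bounded sum. It follows that at any time,
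\[\sum_{e\text{ treated}}\sum_cp_e^cM_e^c=O(LM^*),\]
where $M^*$ is the largest previous value of $M$.

Treating $e$ changes $M$ by $\sum_cM_e^c(p_e^c-I_e^c)/(1-p_e^c)$. Since at most one $I_e^c$ is non-zero, this change is at most $2J$ in absolute value and has conditional variance at most $4J\sum_cp_e^cM_e^c$. Put $\Lambda=2M_0+CL^2J$ for a large constant $C$. Up to the first time that $M$ exceeds $\Lambda$, we have $\langle M\rangle=O(JL\Lambda)$. Proposition~\ref{freedman} then gives $|M-M_0|=O(L\sqrt{J\Lambda})<\Lambda/2$ up to and including that time. So $M$ never exceeds $\Lambda$, and both bounds follow.
\end{proof}

We now check that the process is never stopped. For the first inequality in~\eqref{good}, apply the claim to the part of $\sum_{e\in K}x_eX^c_{w,e}$ that comes from one block. Here $M_0\le10r$, and since $F$ is simple, an edge affects at most two of these terms, so we may take $J=8/(kr)$. The deviation is $O(L/\sqrt k)$ for each block, and hence $O(L^2/\sqrt k)=o(\ell)$ in total. For the second inequality, take $M_0=1$ and $J=4/(kr_e^2)$; the deviation is $O(L/(r_e\sqrt k))=o(\ell/r_e)$. So with high probability, every state is good and the rule does not fail.

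By~\eqref{total} and (P2), the conditional probabilities that the edges at $v$ are not selected add up to $O(\ell k)$ in each block. Part (a) now follows from Proposition~\ref{freedman}.

For (b), apply the claim to $\sum_cx_vX_v^c$ with $J=1$ and to $\sum_cX_v^c$ with $J=2/\ell$. After the last edge, we obtain
\[\sum_cp_v^c\le kx_v+O\big(L\sqrt{kx_v}+L^2\big)\qquad\text{and}\qquad\sum_cX_v^c=O(k).\]
The conditional probability that $v\in U^c$ is zero if $X_v^c=0$, and is otherwise $X_v^c(1/X_v^c-x_v)\le2\mu_vX_v^c$. The loops are selected independently, so Bernstein's inequality gives (b).

Finally, we prove~\eqref{energy}. We have
\[-\langle a,\one_{U^c}-\mu\rangle=\sum_fa(f)(I_f^c-p_f^c)+\sum_fa(f)(p_f^c-x_f).\]
Let $M=\sum_fa(f)^2x_fY_f^c$ and $\Lambda=\mathcal E(a)+L^2\nm a_\infty^2$. By~\eqref{future}, the claim applies to $M$ with $J=8\nm a_\infty^2$. It shows that $M=O(\Lambda)$ throughout, and that $\sum_ep_e^cM_e^c=O(L\Lambda)$.

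The first sum above is a martingale with increments $O(\nm a_\infty)$. Its quadratic variation is at most $\sum_fa(f)^2p_f^c$, which is the final value of $M$. The second sum is the total change of the martingale $\widetilde M=\sum_fa(f)x_fY_f^c$. Defining $\widetilde M_e^c$ as in the claim, we see from~\eqref{future} and the Cauchy--Schwarz inequality that $|\widetilde M_e^c|\le4\nm a_\infty$ and $(\widetilde M_e^c)^2\le2M_e^c$. So $\widetilde M$ has increments $O(\nm a_\infty)$ and quadratic variation $O(L\Lambda)$. By Proposition~\ref{freedman}, both sums are $O(L\sqrt\Lambda)$, as required.
\end{proof}

\section{The inner product rule}\label{s:ip}
In this section, we describe the first two stages of the algorithm and show that they leave every colour class in a balanced state. We shall use the matrix form of Bernstein's inequality; see~\cite{Tropp}.

\begin{proposition}\label{matrix}
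Let $Z_1,Z_2,\dots$ be finitely many independent symmetric $n\times n$ random matrices with mean zero, and suppose that $\nm{Z_i}\le J$ and $\nm{\sum_i\E Z_i^2}\le\Sigma$ in operator norm. Then
\[\P\Big(\Big\lVert\sum_iZ_i\Big\rVert\ge z\Big)\le2n\exp\left(-\frac{z^2}{2(\Sigma+Jz)}\right)\]
for every $z>0$. \qed
\end{proposition}

If $\Delta<L^{30}$, then the greedy algorithm has excess less than $\Delta\le\Delta^{1/3}L^{20}$. We therefore assume that $\Delta\ge L^{30}$, and set
\[\theta=\Delta^{-1/3}\le L^{-10},\qquad\rho=\theta L^3,\qquad\tau=\theta L^5,\qquad\beta=(1-4\tau)/3.\]
Cut $[0,1]$ into three intervals of length $\beta$ followed by four of length $\tau$. Let $F_1,F_2,F_3$ and $H_1,\dots,H_4$ be the graphs that arrive in these intervals, and let $H=H_1\cup\dots\cup H_4$.

We use three disjoint palettes, each of size $k=\lceil\beta\Delta+4L^3\sqrt\Delta\rceil$; note that
\begin{equation}\label{ksize}
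(1-4\tau)\Delta\le3k\le(1-3\tau)\Delta.
\end{equation}
The first palette colours edges of $F_1$ and $H_1$, and learns its inner product from $F_2$. The other two palettes are treated in the same way, with the indices $1,2,3$ shifted cyclically. Nothing below depends on the order of the three long intervals, so we only discuss the first palette. If an instruction for a palette cannot be carried out, we stop using that palette. Edges left uncoloured are dealt with, as they arrive, in Section~\ref{s:complete}.

\medskip
\textbf{Stage 1: Building the colour classes.}
Let $\ell=L^3/\sqrt k$ and $\omega=\beta\Delta/k$, so that $4\ell\le1-\omega=O(\ell)$. We run the weighted rule on $F_1$, putting $r_e=1-\ell-\omega t$ if $e$ arrives a fraction $t$ of the way through its interval. If we set $x_e=0$ for $e\notin F_1$, then every edge of $G$ has $\E x_e=(1-\lambda)/\Delta$, where
\[\lambda=1-\omega+\ell\log\frac{1-\ell}{1-\ell-\omega}.\]
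Observe that $4\ell\le\lambda=O(\ell L)=O(\theta/L)$.

At time $3\beta$, we estimate the deficiency $\sigma_v=1-d_G(v)/\Delta$ of each vertex. Let $\hat d_v=d_{G-H}(v)+Z_v$, where the $Z_v$ are independent with density $(\theta/2)e^{-\theta|z|}$, and let $\hat\sigma_v$ be the point of $[0,1]$ nearest to $1-\hat d_v/(3\beta\Delta)$. We then finish the weighted rule with the loop masses $x_v=(1-\lambda)\hat\sigma_v$.

Whenever an item is selected for a colour $c$, it is \emph{released} from $c$ with probability $\rho$, independently of everything else; this has no effect on the weights. An edge that is selected and not released receives the colour $c$. If a loop is selected and not released, we say that its vertex is \emph{excused} from $c$. Let $W^c$ be the union of the items released from $c$. The vertices of $S^c=U^c\cup W^c$ are then \emph{waiting} for $c$: they neither have an edge of that colour nor are excused from it.

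\medskip
\textbf{Stage 2: Measuring the imbalance.}
Still at time $3\beta$, we compute
\[P=\frac{A(F_2)}{\beta\Delta},\qquad R=\big((1+\theta)\Id+P\big)^{-1},\qquad\xi^c=\one_{U^c}-\mu,\qquad y^c=-\frac1\rho RP\xi^c.\]
The vector $P\xi^c$ is the imbalance of the colour $c$: it estimates the surplus of uncovered vertices in each neighbourhood. For every pair of distinct vertices, define
\[w_{uv}^c=\frac1{\rho\beta\Delta}\cdot\begin{cases}1-\lambda/\rho+y_u^c+y_v^c&\text{if }u,v\in W^c,\\1&\text{if one of }u,v\text{ is in }W^c\text{ and the other is in }U^c,\\0&\text{otherwise.}\end{cases}\]
Also put $w_v^c=\hat\sigma_v(1+y_v^c)$ for $v\in W^c$ and $w_v^c=\hat\sigma_v$ for $v\in U^c$. A late edge $uv$ will receive an available colour $c$ with probability proportional to $w_{uv}^c$. This is our inner product rule, since
\[y_u^c+y_v^c=-\frac1\rho\big\langle\one_u+\one_v,\,R(P\xi^c)\big\rangle.\]

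Let $\Gamma=G-F_1-F_2=F_3\cup H$. The next lemma says that $w^c$ is nearly a fractional perfect matching of $S^c$ in $\Gamma$, even though it was computed without looking at the individual edges of $\Gamma$.

\begin{lemma}\label{balanced}
With high probability, Stages 1 and 2 can be carried out, and the following hold for all vertices $v$ and all colours $c$ of the first palette.
\begin{enumerate}
\item[(a)] We have $0\le w_{uv}^c\le8/(\rho\Delta)$ for all $u\ne v$. If $v\in S^c$, then $0\le w_v^c\le2\hat\sigma_v$ and
\[w_v^c+\sum_{u\in N_\Gamma(v)}w_{uv}^c=1+O(\tau).\]
\item[(b)] The vertex $v$ is waiting for $O(\rho\Delta)$ colours, and for each $uv\in\Gamma$, the weight $w_{uv}^c$ is positive for only $O(\rho^2\Delta)$ colours.
\item[(c)] The vertex $v$ is excused from at most $k\hat\sigma_v+O(L\sqrt{\hat\sigma_v\Delta}+L^2)$ colours.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=A(F_3)/(\beta\Delta)$ and $\bar P=A(G)/\Delta$. We first collect what we need from the arrival times and the noise. By Bernstein's inequality, applied to intervals whose endpoints lie on a fine grid, with high probability the number of edges at any vertex $v$ that arrive in any interval of length $z$ is
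\begin{equation}\label{counts}
zd_G(v)+O\big(\sqrt{z\Delta L}+L\big).
\end{equation}

\begin{claim}\label{times}
With high probability, $F_1$ is paced, $\nm{P-\bar P}\le\theta/4$, and for every vertex $v$,
\begin{enumerate}
\item[(i)] $(P\one)_v$ and $(Q\one)_v$ are within $\theta/4$ of $1-\sigma_v$,
\item[(ii)] $\hat\sigma_v=\sigma_v+O(\theta\rho)$,
\item[(iii)] $\ell\le\mu_v\le2\lambda$ and $(P\mu)_v=\lambda(1-\sigma_v)+O(\theta\rho)$, and
\item[(iv)] $\nm{P(Q-P)\one_v}_2=O(\sqrt L/\Delta)$.
\end{enumerate}
\end{claim}
\begin{proof}
As $\sqrt{\Delta L}=o(\ell k)$ and $\sqrt{L/\Delta}=o(\theta)$, both (i) and the pacing conditions follow from~\eqref{counts}. Proposition~\ref{matrix}, with one summand for each edge and $J,\Sigma=O(1/\Delta)$, gives $\nm{P-\bar P}=O(\sqrt{L/\Delta})$. For (ii), use~\eqref{counts} for $H$ together with $|Z_v|=O(L/\theta)$, noting that $\sqrt{\tau\Delta L}=L^3/\theta=\theta\rho\Delta$.

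For (iii), put $\phi_v=\sum_{e\ni v}(x_e-\E x_e)$, the sum being over the edges of $G$ at $v$. By (ii), we have $\mu_v=\lambda-\phi_v+O(\theta\rho)$. Since $\phi_v=O(\sqrt{L/\Delta})=o(\ell)$ and $\theta\rho=o(\ell)$, the bounds on $\mu_v$ follow. It remains to bound $(P\phi)_v$. Condition on the times of the edges at $v$, which determine the row of $P$ indexed by $v$. These edges contribute $O(1/\Delta)$ to $(P\phi)_v$. The other edges contribute at most $\Delta^2$ independent summands with mean zero, each of size $O(\Delta^{-2})$. Hence $(P\phi)_v=O(\sqrt L/\Delta)=O(\theta\rho)$.

For (iv), the coordinate indexed by $u\ne v$ is $\sum_wP_{uw}(Q-P)_{wv}$, where $w$ runs over the $n_{uv}$ common neighbours of $u$ and $v$ in $G$. The summands are independent, have mean zero and are $O(\Delta^{-2})$, so this coordinate is $O(\sqrt{n_{uv}L}/\Delta^2)$ by Hoeffding's inequality. The coordinate indexed by $v$ is $O(1/\Delta)$. As $\sum_un_{uv}\le\Delta^2$, we are done.
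\end{proof}

Fix times and noise satisfying~\eqref{counts} and Claim~\ref{times}. The input to the weighted rule is then fixed, so Lemma~\ref{weighted} applies, and (c) follows at once. The symmetric non-negative matrix $P$ has row sums at most $1+\theta/4$. Hence $R$ exists, is positive definite, commutes with $P$, and has norm at most $2/\theta$ as an operator on both $\ell_2$ and $\ell_\infty$.

We now fix a colour and drop it from the notation.

\begin{claim}\label{correction}
With high probability, for every vertex $v$,
\begin{enumerate}
\item[(i)] $y_v=O(1/L)$ and $(Qy)_v=(Py)_v+O(\theta)$,
\item[(ii)] $|N_G(v)\cap U|=O(\theta\Delta)$ and $|N_H(v)\cap U|=O(\rho\tau\Delta)$, and
\item[(iii)] $(Q\one_U)_v=(P\xi)_v+\lambda(1-\sigma_v)+O(\theta\rho)$.
\end{enumerate}
\end{claim}
\begin{proof}
Since $x_e\le4/\Delta$ and $x_v\le\sigma_v+O(\theta\rho)$, every $a\in\R^V$ satisfies
\begin{align*}
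\mathcal E(a)&\le\frac4\Delta\sum_{uv\in G}(a_u+a_v)^2+4\sum_v\sigma_va_v^2+\theta\nm a_2^2\\
&=4\langle a,(\Id+\bar P)a\rangle+\theta\nm a_2^2\le4\langle a,R^{-1}a\rangle.
\end{align*}
In particular, $\mathcal E(Rb)\le8\nm b_2^2/\theta$. So for any vector $b$ determined by the arrival times, \eqref{energy} gives
\begin{equation}\label{resolvent}
|\langle Rb,\xi\rangle|=O\big(L^2\theta^{-1/2}\nm b_2+L^2\theta^{-1}\nm b_\infty\big).
\end{equation}
Take $b=P\one_v$, for which $\nm b_2=O(\theta^{3/2})$ and $\nm b_\infty=O(\theta^3)$. The left-hand side of~\eqref{resolvent} is then $\rho|y_v|$, so $y_v=O(L^2\theta/\rho)=O(1/L)$. Next, take $b=P(Q-P)\one_v$, for which $\nm b_\infty\le\nm b_2=O(\theta^3\sqrt L)$. The left-hand side is now $\rho|((Q-P)y)_v|$, and the right-hand side is $O(\theta^2L^{5/2})=O(\theta\rho)$. This proves (i).

If $Y\subset V$ is determined by the arrival times, then $\mathcal E(\one_Y)\le2|Y|$, so~\eqref{energy} gives $|Y\cap U|\le2\lambda|Y|+O(L^2\sqrt{|Y|})$. Since $d_G(v)\le\Delta$ and $d_H(v)=O(\tau\Delta)$, this proves (ii).

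For (iii), we expose the randomness in a different order. Reveal $F_1$ and $H$ with their times, the noise, and the random choices of the weighted rule on $F_1$. This determines $U$, while each remaining edge lies in $F_2$ or $F_3$ independently and with equal probability. By (ii) and Hoeffding's inequality, with high probability,
\[((Q-P)\one_U)_v=O\big(\sqrt{\theta\Delta L}/\Delta\big)=O(\theta\rho).\]
Now write $P\one_U=P\xi+P\mu$ and use Claim~\ref{times}(iii).
\end{proof}

The bounds on the individual weights in (a) follow from Claim~\ref{correction}(i), as $\lambda/\rho=o(1)$. Now condition on everything except the decisions to release items; this determines $U$ and $y$. The selected items partition $V\setminus U$ into sets of size at most two. So for any fixed vector $g$ with $\nm g_\infty\le2$ and at most $\Delta$ non-zero entries, Bernstein's inequality gives
\begin{equation}\label{release}
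\frac1{\rho\beta\Delta}\sum_{u\in W}g_u=\frac1{\beta\Delta}\sum_{u\notin U}g_u+O(\theta).
\end{equation}
For each vertex $v$, we apply this to the indicators of $N_H(v)$ and $N_{F_3}(v)$, and to the vector with entries $1-\lambda/\rho+y_u+y_v$ for $u\in N_{F_3}(v)$.

By~\eqref{release} and Claim~\ref{correction}(ii), the edges of $H$ contribute $O(\tau)$ to the sum in (a). Moreover, for our vectors $g$, dropping the restriction $u\notin U$ in~\eqref{release} costs only $O(\theta)$. If $v\in U$, the expression in (a) is therefore
\[\hat\sigma_v+(Q\one)_v+O(\tau)=1+O(\tau).\]
If $v\in W$, it is
\[\sigma_v(1+y_v)+\Big(1-\frac\lambda\rho+y_v\Big)(1-\sigma_v)+(Qy)_v+\frac{(Q\one_U)_v}\rho+O(\tau).\]
By Claim~\ref{correction} and the definition of $y$, this equals
\[1+y_v+(Py)_v+\frac{(P\xi)_v}\rho+O(\tau)=1-\theta y_v+O(\tau)=1+O(\tau),\]
which proves (a).

It remains to prove (b). By Lemma~\ref{weighted}(b), each vertex lies in $O(\lambda\Delta)=O(\rho\Delta)$ of the sets $U^c$, and it lies in each $W^c$ with conditional probability at most $\rho$. If $uv\in\Gamma$, then no item contains both $u$ and $v$. So $w_{uv}^c>0$ has conditional probability at most $\rho^2$ when $u,v\notin U^c$, and at most $\rho$ otherwise. Releases from different colours are independent and $\rho^2\Delta\ge L$, so the Chernoff bound gives (b).
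\end{proof}

\section{Completing the colouring}\label{s:complete}
We now use the weights $w^c$ to serve the waiting vertices.

\medskip
\textbf{Stage 3: Completing the colour classes.}
Define $T$ by $e^{-T}=\tau L^2$, so that $1\le T\le L$, and put $h=\tau/(\beta T)$. Rescale time linearly so that $H_1$ arrives during $[0,T]$, and let $S^c(s)$ be the set of vertices waiting for $c$ at time $s$. An edge $uv$ that arrives at time $s$ receives at most one colour, getting $c$ with probability
\[\pi_{uv}^c(s)=\frac{e^sw_{uv}^c}h\,\one_{\{u,v\in S^c(s)\}}.\]
If it receives $c$, then both its ends stop waiting for $c$. In addition, each $v\in S^c$ has an independent exponential clock of rate $w_v^c$. If this clock rings while $v$ is waiting for $c$, then $v$ is excused from $c$ and stops waiting for it.

\begin{lemma}\label{finish}
With high probability, Stage 3 can be carried out, each vertex $v$ is excused from $O(\rho L\hat\sigma_v\Delta+L)$ colours during it, and each vertex is left waiting for $O(L^{10}/\theta)$ colours.
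\end{lemma}

\begin{proof}
We condition on $F_1$ and $F_2$ with their times, on the noisy degrees $(\hat d_v)$, and on the selections and releases made for the first palette. We do not condition on $F_3$, on the noise itself, or on anything done with the other palettes. The information we have fixed determines $\Gamma$ and all the weights, so we may assume that it satisfies the conclusions of Lemma~\ref{balanced}. All rates below are conditional on this information and on the history of Stage 3. Call an edge of $\Gamma$ \emph{unseen} if it has not yet arrived as an edge of $H_1$.

\begin{claim}\label{hazard}
At all times, every unseen edge arrives at rate $(1+O(\tau))h$.
\end{claim}
\begin{proof}
Given only $F_1$ and $F_2$, the original arrival times of the edges of $\Gamma$ are independent and uniform on a set of measure $\beta+4\tau$. Conditioning on the noisy degrees multiplies their joint density by a constant times
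\[\prod_v\exp\big(-\theta|\hat d_v-d_{G-H}(v)|\big).\]
Changing the time of one edge changes this product by a factor of at most $e^{2\theta}$. The random choices for the first palette depend only on information already revealed, so they introduce no further factor. Hence, even given the times of all other edges, the time of an edge has density $(1+O(\theta))/(\beta+4\tau)$, and the edge lies outside $H_1$ with probability $1-O(\tau)$. As a unit of rescaled time has length $\tau/T$, the claim follows.
\end{proof}

For each colour $c$ and each $v\in S^c(0)$, define
\[D_v^c(s)=e^s\sum_{\substack{u\in S^c(s)\\uv\text{ unseen}}}w_{uv}^c,\qquad\text{and let}\qquad\delta(s)=\max_{c,v}|D_v^c(s)+w_v^c-1|.\]
By Lemma~\ref{balanced}(a), we have $\delta(0)=O(\tau)$. Let $\zeta$ be the first time at which $\delta\ge1/L$ or $\sum_c\pi_{uv}^c\ge1$ for some $uv\in\Gamma$, and let $\zeta=T$ if there is no such time. Before $\zeta$, a vertex $u\in S^c(s)$ stops waiting for $c$ at rate
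\begin{equation}\label{rate}
(1+O(\tau))D_u^c(s)+w_u^c,
\end{equation}
which is within $\delta(s)+O(\tau)$ of $1$.

A summand of $D_v^c$ disappears when $u$ stops waiting or when $uv$ arrives, and the latter happens at rate $O(\tau)$. The factor $e^s$ exactly compensates for disappearance at rate $1$. Since $D_v^c\le1+1/L$ before $\zeta$, the drift of $D_v^c$ is at most $(1+1/L)\delta(s)+O(\tau)$ in absolute value.

At most two summands disappear at once. So up to time $s\le\zeta$, the martingale part of $D_v^c$ has jumps $O(e^s/(\rho\Delta))$ and quadratic variation $O(e^s/(\rho\Delta))$. We apply Proposition~\ref{freedman} on $[0,j]$ for each integer $j\le T+1$. As $L/(\rho\Delta)\le\theta^2$ and $\theta e^{T/2}\le1$, with high probability all these martingales are $O(\theta e^{s/2})$ for all $s\le\zeta$. Consequently,
\[\delta(s)\le O(\tau e^{s/2})+\Big(1+\frac1L\Big)\int_0^s\delta(z)\,dz\qquad\text{for all }s\le\zeta.\]
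Since $T\le L$, Gronwall's inequality gives
\begin{equation}\label{deltasmall}
\delta(s)=O(\tau e^s)=O(L^{-2})\qquad\text{for all }s\le\zeta.
\end{equation}

Next, fix a vertex $v$ and a set $\mathcal C$ of colours, and let $N_s$ be the number of colours in $\mathcal C$ for which $v$ is waiting at time $s$. Put $\alpha=1-2/L$. By~\eqref{rate}, before $\zeta$ the process $N_s$ decreases in unit steps at rate at least $\alpha N_s$. For an integer $j\le T$, it follows that $(1+e^{-\alpha(j-s)})^{N_s}$, stopped at $\min(j,\zeta)$, is a supermartingale. Hence
\[\E\big[2^{N_j}\one_{\{\zeta\ge j\}}\big]\le\exp\big(|\mathcal C|e^{-\alpha j}\big).\]
By Markov's inequality and the monotonicity of $N_s$, with high probability,
\begin{equation}\label{decay}
N_s=O\big(|\mathcal C|e^{-s}+L\big)\qquad\text{for all }s\le\zeta.
\end{equation}

For $uv\in\Gamma$, apply~\eqref{decay} to $\mathcal C=\{c:w_{uv}^c>0\}$. Using Lemma~\ref{balanced}, we find that for all $s\le\zeta$,
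\[\sum_c\pi_{uv}^c(s)=O\big(\rho^2\Delta e^{-s}+L\big)\cdot\frac{e^sL}{\rho\tau\Delta}=O\Big(\frac{\rho L}\tau+\frac1{\rho\tau^2\Delta}\Big)=O(1/L).\]
Together with~\eqref{deltasmall}, this shows that $\zeta=T$, so Stage 3 can be carried out.

Now apply~\eqref{decay} to the $O(\rho\Delta)$ colours for which $v$ is waiting at time $0$. At time $T$, only $O(\rho\tau\Delta L^2+L)=O(L^{10}/\theta)$ of them remain. Finally, each of the $O(\rho\Delta)$ clocks at $v$ rings by time $T$ with probability at most $2\hat\sigma_vL$, so the Chernoff bound gives the estimate on the number of excuses.
\end{proof}

We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{upper}]
As noted above, we may assume that $\Delta\ge L^{30}$. Run the three stages for each of the three palettes, and let $G'$ be the graph of edges left uncoloured; it contains all of $H_4$. We assume that~\eqref{counts} and the conclusions of Claim~\ref{times} and Lemmas~\ref{balanced} and~\ref{finish} hold for all three palettes.

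In total, a vertex $v$ is excused from at most
\[3k\hat\sigma_v+O\big(L\sqrt{\hat\sigma_v\Delta}+\rho L\hat\sigma_v\Delta+L^2\big)\]
colours. The first error term is at most $\tau\hat\sigma_v\Delta+O(L^2/\tau)$, and the second is at most $\tau\hat\sigma_v\Delta$. By~\eqref{ksize} and Claim~\ref{times}(ii), the number of excuses is thus at most
\[(1-\tau)\hat\sigma_v\Delta+O(L^2/\tau)=(1-\tau)(\Delta-d_G(v))+O(L^3/\theta).\]
Each of the $3k$ colours appears at $v$ unless $v$ is excused from it or is left waiting for it. By~\eqref{counts}, $(1-\tau)d_G(v)+O(L^3/\theta)$ edges at $v$ arrive before time $1-\tau$. It follows that $G'-H_4$ has maximum degree at most
\[D=(1-\tau)\Delta-3k+L^{11}/\theta,\]
and~\eqref{ksize} shows that $2\tau\Delta\le D\le4\tau\Delta$.

We colour $G'$, as its edges arrive, by the weighted rule with zero loop masses and a fourth palette of size
\[k'=\big\lceil D+\tau\Delta+10L^3\sqrt{\tau\Delta}\,\big\rceil\le6\tau\Delta.\]
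With $\ell'=L^3/\sqrt{k'}$, an edge arriving at time $t$ is given the number $r_e=\ell'+\min(\tau,1-t)\Delta/k'$.

Let us check that $G'$ is then paced. Write $r=\ell'+z\Delta/k'$ with $z\ge0$. If $z>\tau$, then no edge has $r_e\ge r$. If $z\le\tau$, then by~\eqref{counts}, the number of edges at a vertex with $r_e\ge r$ is at most
\[D+(\tau-z)\Delta+O\big(\sqrt{\tau\Delta L}\big)\le k'-\ell'k'-z\Delta=(1-r)k'.\]
This gives (P1). If $z<\tau$, then at most $z\Delta+O(\sqrt{\tau\Delta L})\le rk'$ edges at a vertex have $r_e\le r$. If $z\ge\tau$, then $r\ge1/6$, and all degrees in $G'$ are at most $k'\le10rk'$. This gives (P2).

The graph $G'$ and its times are independent of the random choices made for the fourth palette, so Lemma~\ref{weighted}(a) applies. With high probability, the edges that remain uncoloured form a graph of maximum degree $O(L^4\sqrt{k'})=O(L^7/\theta)$. We colour all such edges greedily with fresh colours as they arrive, which also ensures that the algorithm always produces a proper colouring. With high probability, the total number of colours is at most
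\[3k+k'+O(L^7/\theta)=\Delta+O\big(\Delta^{1/3}L^{11}\big).\]
The algorithm inverts three matrices and otherwise does a polynomial amount of work for each edge and each colour. This completes the proof.
\end{proof}

\section{Conclusion}\label{s:conc}
First, our lower bound depends on the degrees being hidden, and says nothing about regular graphs. For these, one could try to apply the correction of Section~\ref{s:ip} repeatedly, at smaller and smaller densities. Can a regular graph in random order be coloured online with excess polylogarithmic in $n$?

Next, our algorithm uses the number of edges to tell the time, whereas the algorithms of~\cite{BSVW,DGS} do not need this information. Proposition~\ref{lower} holds with or without it. We expect that Theorem~\ref{upper} also survives when $m$ has to be estimated from the input, but we have not proved this. Our argument also uses the simplicity of $G$ throughout, and it would be interesting to know the optimal excess for bipartite multigraphs, the setting of~\cite{AMSZ}.

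Finally, a polylogarithmic factor separates our two bounds. We have made no effort to reduce it, and because of this factor, Theorem~\ref{upper} improves on earlier work only when $\Delta$ exceeds a large power of $\log n$. Determining the exact order of the excess, even when $n$ is polynomial in $\Delta$, remains open.

\begin{thebibliography}{99}

\bibitem{AMSZ} G.~Aggarwal, R.~Motwani, D.~Shah and A.~Zhu, \emph{Switch scheduling via randomized edge coloring}, Proc. FOCS 2003.

\bibitem{ANSV} J.~Aru, B.~Narayanan, A.~Scott and R.~Venkatesan, \emph{Balancing sums of random vectors}, Discrete Analysis (2018), Paper No.~4.

\bibitem{BMM} B.~Bahmani, A.~Mehta and R.~Motwani, \emph{Online graph edge-coloring in the random-order arrival model}, Theory Comput. \textbf{8} (2012), 567--595.

\bibitem{BMN} A.~Bar-Noy, R.~Motwani and J.~Naor, \emph{The greedy algorithm is optimal for on-line edge coloring}, Inform. Process. Lett. \textbf{44} (1992), 251--253.

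\bibitem{BB} P.~Bennett and T.~Bohman, \emph{A natural barrier in random greedy hypergraph matching}, Combin. Probab. Comput. \textbf{28} (2019), 816--825.

\bibitem{BGW} S.~Bhattacharya, F.~Grandoni and D.~Wajc, \emph{Online edge coloring algorithms via the nibble method}, Proc. SODA 2021; arXiv:2010.16376.

\bibitem{BSVW} J.~Blikstad, O.~Svensson, R.~Vintan and D.~Wajc, \emph{Online edge coloring is (nearly) as easy as offline}, Proc. STOC 2024; arXiv:2402.18339.

\bibitem{BSVW2} J.~Blikstad, O.~Svensson, R.~Vintan and D.~Wajc, \emph{Online edge coloring: sharp thresholds}, arXiv:2507.21560 (2025).

\bibitem{CPW} I.~R.~Cohen, B.~Peng and D.~Wajc, \emph{Tight bounds for online edge coloring}, Proc. FOCS 2019; arXiv:1904.09222.

\bibitem{CW} I.~R.~Cohen and D.~Wajc, \emph{Randomized online matching in regular graphs}, Proc. SODA 2018.

\bibitem{DGS} A.~Dudeja, R.~Goswami and M.~Saks, \emph{Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs}, Proc. SODA 2025; arXiv:2406.13000.

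\bibitem{DMNS} C.~Dwork, F.~McSherry, K.~Nissim and A.~Smith, \emph{Calibrating noise to sensitivity in private data analysis}, Proc. TCC 2006.

\bibitem{Freedman} D.~A.~Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. \textbf{3} (1975), 100--118.

\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus, \emph{The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$}, Mem. Amer. Math. Soc. \textbf{284} (2023).

\bibitem{KLSST} J.~Kulkarni, Y.~P.~Liu, A.~Sah, M.~Sawhney and J.~Tarnawski, \emph{Online edge coloring via tree recurrences and correlation decay}, Proc. STOC 2022.

\bibitem{McKay} B.~D.~McKay, \emph{Asymptotics for 0-1 matrices with prescribed line sums}, Enumeration and Design, Academic Press, 1984, 225--238.

\bibitem{Tropp} J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

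\bibitem{vdG} S.~van de Geer, \emph{Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes}, Ann. Statist. \textbf{23} (1995), 1779--1801.

\bibitem{Vizing} V.~G.~Vizing, \emph{On an estimate of the chromatic class of a $p$-graph}, Diskret. Analiz \textbf{3} (1964), 25--30.

\end{thebibliography}
\end{document}
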